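\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
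\newcommand{\ot}{\otimes}
\newcommand{\otb}{\mathbin{\bar{\otimes}}}
\newcommand{\act}{\curvearrowright}
\newcommand{\cross}{\rtimes}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{On the Neshveyev--St\o rmer conjecture for mixing actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Neshveyev and St\o rmer conjectured that a free weakly mixing action $\Gamma\act X$ of an abelian group can be recovered from the inclusion $L(\Gamma)\subset L^\infty(X)\cross\Gamma$. We prove this for every mixing transformation, and more generally for every mixing action of a countable abelian group which is not a torsion group. We also determine all isomorphisms of these inclusions. Popa had obtained such a result for clustering actions, such as Bernoulli shifts. Our proof shows that the discrepancy between two crossed product decompositions is precompact, and then removes it using the dichotomy between compactness and weak mixing. It applies as well to every ergodic transformation which is not $\frac12$-partially rigid, even one with eigenvalues. Finally, we show that the conjecture holds for the generic transformation.
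\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

In this paper, $\Gamma$ and $\Lambda$ are countably infinite abelian groups, written additively. Unless we say otherwise, an \emph{action} is a free ergodic measure-preserving action on a standard probability space. For an action $\sigma:\Gamma\act(X,\mu)$, the crossed product $M_\sigma\coloneqq L^\infty(X)\cross\Gamma$ is the hyperfinite II$_1$ factor. It comes with two maximal abelian subalgebras (masas): the Cartan subalgebra $L^\infty(X)$, and the algebra $L(\Gamma)$ generated by the canonical unitaries $u_g$.

By \cite{CFW}, the position of the first masa in $M_\sigma$ does not depend on the action. The second one is more sensitive. It is a Cartan subalgebra if $\sigma$ has discrete spectrum, and it is singular if $\sigma$ is weakly mixing \cite{nielsen,packer}. Neshveyev and St\o rmer \cite{NS} showed that it retains spectral information about $\sigma$, and they conjectured that for weakly mixing actions it retains everything. That is, if $\sigma:\Gamma\act X$ and $\beta:\Lambda\act Y$ are weakly mixing and there is an isomorphism
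\begin{equation}\label{eq:pairs}
\Theta:M_\sigma\to M_\beta\qquad\text{with}\qquad \Theta(L(\Gamma))=L(\Lambda),
\end{equation}
then $\sigma$ and $\beta$ should be \emph{conjugate}. This means that there are a group isomorphism $\delta:\Gamma\to\Lambda$ and a trace-preserving isomorphism $\Delta:L^\infty(X)\to L^\infty(Y)$ with $\Delta\circ\sigma_g=\beta_{\delta(g)}\circ\Delta$ for all $g$.

They also discussed a stronger conjecture, which concerns the form of the automorphisms of the pair $L(\Gamma)\subset M_\sigma$. Let us call $\Theta$ as in \eqref{eq:pairs} an \emph{isomorphism of pairs}. We call it \emph{standard} if there are a conjugacy $(\Delta,\delta)$, a character $\chi\in\widehat\Gamma$, and a unitary $w\in L(\Lambda)$ such that
\[
\Theta(bu_g)=\chi(g)\,w\Delta(b)v_{\delta(g)}w^*\qquad(b\in L^\infty(X),\ g\in\Gamma),
\]
where the $v_\lambda$ are the canonical unitaries of $M_\beta$.

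Neshveyev and St\o rmer proved their conjecture under the additional assumption that $\Theta(L^\infty(X))$ and $L^\infty(Y)$ are unitarily conjugate. Popa \cite{popa-strong} removed this assumption for clustering actions. Clustering is a decay condition on higher-order correlations, which holds for instance for Bernoulli shifts. Chifan and Das \cite{chifan-das} studied the analogous question for icc groups. They answered it for mixing extensions of free distal actions, and listed the case of general mixing actions as open. For abelian groups, Popa's theorem is the closest earlier result known to us. It leaves the conjecture open for a general mixing transformation, and even for a general transformation with Lebesgue spectrum.

\subsection*{Main results}

Our first result settles the conjecture, in its strong form, for all mixing transformations.

\begin{mthm}\label{thm:mixing}
Suppose that $\Gamma$ is not a torsion group and that $\sigma:\Gamma\act X$ is mixing. Let $\beta:\Lambda\act Y$ be any action. Then every isomorphism of pairs $M_\sigma\to M_\beta$ is standard. In particular, if such an isomorphism exists, then $\Gamma\cong\Lambda$ and the two actions are conjugate.
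\end{mthm}

We assume no rate of mixing and nothing about higher-order correlations. The theorem thus covers time-one maps of horocycle flows, mixing rank one transformations, and Ledrappier's $\Z^2$-action \cite{ledrappier}, which is not mixing of all orders. It also computes the automorphism group of the pair, see Corollary~\ref{cor:aut}.

The proof needs much less than mixing. Define the \emph{rigidity rate} of $\sigma$ by
\[
r(\sigma)\coloneqq\inf_{\cP}\ \sup_{g\neq0}\ \sum_{P\in\cP}\mu(P\cap gP),
\]
where $\cP$ ranges over the finite measurable partitions of $X$. We have $r(\sigma)=0$ if $\sigma$ has a free mixing factor, and $r(\sigma)<\frac12$ unless $\sigma$ is $\frac12$-partially rigid (see Subsection~\ref{ssec:rate}).

\begin{mthm}\label{thm:rate}
Let $\sigma:\Gamma\act X$ and $\beta:\Lambda\act Y$ be actions with $r(\sigma)<\frac12$, and let $\Theta:M_\sigma\to M_\beta$ be an isomorphism of pairs.
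\begin{itemize}
\item[(i)] If the restriction of $\sigma$ to some finitely generated subgroup is weakly mixing, then $\Theta$ is standard.
\item[(ii)] If $\Gamma=\Lambda=\Z$, then the transformation $\sigma_1$ is isomorphic to $\beta_1$ or to $\beta_1^{-1}$.
\end{itemize}
\end{mthm}

Part (ii) goes beyond the conjecture, since it does not assume weak mixing. While all irrational rotations give the same pair, the compact extension $(x,y)\mapsto(x+\alpha,y+x)$ of a rotation is determined by its pair among all ergodic transformations, up to inversion (Example~\ref{ex:anzai}).

The generic transformation is rigid, so that its rigidity rate is $1$. We reach it by a separate spectral argument.

\begin{mthm}\label{thm:generic}
Let $\sigma:\Gamma\act X$ be weakly mixing, and suppose that the diagonal action on $X\times X$ has spectral multiplicity at most two. Then every action $\beta$ which admits an isomorphism of pairs $M_\sigma\to M_\beta$ is conjugate to $\sigma$. In particular, the Neshveyev--St\o rmer conjecture holds for the generic transformation.
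\end{mthm}

These theorems do not cover all weakly mixing actions. Remark~\ref{rem:limits} says what is left out.

We use the terminology of Jamneshan and Spaas \cite{JS}, who study precompactness and weak mixing for a tracial $W^*$-dynamical inclusion, as well as its relatively independent self-joining. If we identify the two sides of \eqref{eq:pairs}, we obtain one inclusion $A\subset M$ on which both groups act by conjugation. The self-joining of $M$ over $A$ can be realized as the algebra $L^\infty(X\times X)\cross\Gamma$. We show that the two groups of unitaries agree up to scalars exactly when the two copies of $L^\infty(Y)$ in this algebra commute, and that the actions are then conjugate (Proposition~\ref{prop:criterion}). Weak mixing forces this commutation as soon as the unitaries $u_g$ form a precompact set modulo $\Lambda$.

The main new step is to prove this precompactness. For an automorphism $\theta$ of the pair which is close to the identity, we find a gap: the unitary $\theta(u_g)u_g^*$ is either very close to the scalars or at a definite distance from them, uniformly in $g$ (Lemma~\ref{lem:gap}). One cannot cross this gap while walking through the Cayley graph of a finitely generated subgroup. We apply this to the dual action of $\widehat\Lambda$.

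The principle of upgrading pointwise convergence of a deformation to uniform convergence comes from Popa's deformation/rigidity theory \cite{popa-strong,popa-cocycle}. Comparing two groups of unitaries through Fourier coefficients and the dual (co)action is in the spirit of \cite{IPV,chifan-das}. The arguments in \cite{NS,popa-strong,chifan-das} pass from the Cartan subalgebras to the groups, whereas we identify the groups first.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} sets up notation and tools. Section~\ref{sec:gap} contains the gap estimate and the precompactness statement. In Section~\ref{sec:joinings} we compare two decompositions inside the self-joining. Theorems~\ref{thm:mixing} and~\ref{thm:rate} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:generic} in Section~\ref{sec:generic}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Two decompositions of a pair}

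An isomorphism of II$_1$ factors preserves the trace $\tau$. We may therefore use $\Theta$ to identify the two crossed products, and from now on we assume that
\[
M=B\cross_\sigma\Gamma=C\cross_\beta\Lambda,\qquad A=L(\Gamma)=L(\Lambda),
\]
where $B=L^\infty(X)$ and $C=L^\infty(Y)$. Both $B$ and $C$ are masas in $M$. We write $E_N$ for the trace-preserving conditional expectation onto a subalgebra $N$, and $\Aut(M,A)$ for the group of automorphisms of $M$ which map $A$ onto itself, with the topology of pointwise $\norm{\cdot}_2$-convergence. The unitary group $\cU(A)$ carries the $\norm{\cdot}_2$-topology, which is the strong$^*$ operator topology for its action on $\cH\coloneqq L^2(A)$. Inner products are linear in the second variable.

Put $\bT\Gamma\coloneqq\{zu_g\mid z\in\bT,\,g\in\Gamma\}$, and define $\bT\Lambda$ likewise. Both $(u_g)$ and $(v_\lambda)$ are orthonormal bases of $\cH$. Hence $\bT\Gamma\subset\bT\Lambda$ already implies $\bT\Gamma=\bT\Lambda$, and in that case
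\begin{equation}\label{eq:delta}
u_g=\chi(g)v_{\delta(g)}
\end{equation}
for a character $\chi$ and an isomorphism $\delta:\Gamma\to\Lambda$. If moreover $B$ and $C$ are conjugate by a unitary of $A$, then $\Theta$ is standard, because this unitary commutes with both groups.

\begin{lemma}\label{lem:normalizer}
If $w\in\cU(A)$ and $wCw^*$ commutes with $C$, then $w\in\bT\Lambda$.
\end{lemma}
\begin{proof}
Since $C$ is a masa, $wcw^*\in C$ for all $c\in C$. Write $w=\sum_\lambda w_\lambda v_\lambda$ with $w_\lambda\in\C$. Comparing Fourier coefficients in $wc=(wcw^*)w$ gives $\beta_\lambda(c)=wcw^*$ whenever $w_\lambda\neq0$. By freeness, this can hold for all $c$ for only one $\lambda$.
\end{proof}

\subsection{Compact and weakly mixing extensions}\label{ssec:dichotomy}

Let $Z_\sigma\subset B$ be the Kronecker factor, that is, the algebra generated by the eigenfunctions. The action $\sigma$ is weakly mixing if $Z_\sigma=\C1$, or equivalently if there is a sequence $g_n$ with $\tau(b'\sigma_{g_n}(b))\to\tau(b')\tau(b)$ for all $b,b'\in B$.

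Conjugation by the $u_g$ turns $A\subset M$ into a dynamical inclusion in the sense of \cite{JS}. Every eigenfunction $b$ generates an invariant right $A$-module $bL^2(A)$ of rank one, so $Z_\sigma\cross\Gamma$ is a compact extension of $A$ by \cite[Theorem~A]{JS}. At the other extreme, $M$ is \emph{weakly mixing relative to $A$} if for every finite $F\subset M\ominus A$ and $\eps>0$ there is $g$ with $\norm{E_A(xu_gyu_g^*)}_2\leq\eps$ for all $x,y\in F$. By a criterion of Popa (\cite[Lemma~2.10]{popa-cocycle}, see also \cite[Proposition~5.1]{JS}), this holds if and only if every invariant vector of $L^2(M)\ot_AL^2(M)$ lies in $L^2(A)$. This explains the following known fact.

\begin{lemma}\label{lem:wm}
The action $\sigma$ is weakly mixing if and only if $\beta$ is.
\end{lemma}
\begin{proof}
For $b,b'\in B$ we have $E_A(u_kb'\cdot u_g(bu_l)u_g^*)=\tau(b'\sigma_g(b))u_{k+l}$. By linearity and Kaplansky's density theorem, $\sigma$ is therefore weakly mixing if and only if $M$ is weakly mixing relative to $A$. A vector of $L^2(M)\ot_AL^2(M)$ is $\Gamma$-invariant exactly when it commutes with $A$, and the same is true for $\Lambda$. So Popa's criterion is the same condition for the two groups.
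\end{proof}

\subsection{Slices and the relatively independent self-joining}\label{ssec:slices}

Identify $L^2(M)$ with $L^2(B)\ot\cH$ via $u_gb\mapsto b\ot u_g$, and let $e_g\in\bB(\cH)$ be the projection onto $\C u_g$. The $e_g$ generate a copy of $\ell^\infty(\Gamma)$. Left multiplication becomes the embedding $\pi:M\to B\otb\bB(\cH)$ given by
\[
\pi(a)=1\ot a\quad(a\in A),\qquad \pi(b)=\sum_g\sigma_{-g}(b)\ot e_g\quad(b\in B).
\]
Since $\Gamma$ is abelian, one checks on these generators that
\begin{equation}\label{eq:covariance}
(\sigma_g\ot\id)\pi(x)=\pi(u_gxu_g^*)=(\id\ot\Ad u_g)\pi(x)\qquad(x\in M).
\end{equation}
The \emph{slices} of $x\in M$ are the operators
\[
S_b(x)\coloneqq(\tau\ot\id)\big((b\ot1)\pi(x)\big)\in\bB(\cH)\qquad(b\in B).
\]
They satisfy $S_b(x)^*=S_{b^*}(x^*)$. A von Neumann algebra $N\subset\bB(\cH)$ contains all slices of $x$ if and only if $\pi(x)$ commutes with $1\ot N'$, that is, if and only if $\pi(x)\in B\otb N$.

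The slices of elements of $B$ are the functions $g\mapsto\tau(b\sigma_{-g}(b'))$. They separate the points of $\Gamma$, and so they generate $\ell^\infty(\Gamma)$. Consequently, the slices of elements of $M$ generate $\ell^\infty(\Gamma)\vee A=\bB(\cH)$. We also note that
\begin{equation}\label{eq:inB}
\pi(x)\in B\otb\ell^\infty(\Gamma)\quad\Longrightarrow\quad x\in B,
\end{equation}
because such an $x$ commutes with $B$.

In leg notation, $\pi(M)_{13}$ and $\pi(M)_{23}$ generate a copy of $(B\otb B)\cross\Gamma$ inside $B\otb B\otb\bB(\cH)$. Its trace takes the value $\tau(E_A(x)E_A(y))$ on $\pi(x)_{13}\pi(y)_{23}$, which is the formula defining the relatively independent self-joining of $M$ over $A$ in \cite[\S4]{JS}. By slicing the first two legs, we see that $\pi(x)_{13}$ commutes with $\pi(y)_{23}$ exactly when all slices of $x$ commute with all slices of $y$. We will always work with the joining through slices.

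Finally, for normal unital positive maps $\Phi_n,\Phi:B\to B$, we say that $\Phi_n\to\Phi$ \emph{weakly} if $\tau(b'\Phi_n(b))\to\tau(b'\Phi(b))$ for all $b,b'\in B$. Testing against product functionals then shows that
\begin{equation}\label{eq:weak}
(\Phi_n\ot\id)(a)\to(\Phi\ot\id)(a)\quad\text{weakly, for all }a\in B\otb\bB(\cH).
\end{equation}

\subsection{The rigidity rate}\label{ssec:rate}

We view a finite partition $\cP$ of $X$ as a family of projections in $B$, and put
\[
r_\cP(g)\coloneqq\sum_{P\in\cP}\tau(P\sigma_g(P)),\qquad E_\cP(x)\coloneqq\sum_{P\in\cP}PxP.
\]
Then $E_\cP$ is an orthogonal projection on $L^2(M)$, and $r_{\sigma_h(\cP)}=r_\cP$ for all $h\in\Gamma$. For $a=\sum_ga_gu_g\in A$ we have $E_\cP(a)=\sum_ga_g\big(\sum_PP\sigma_g(P)\big)u_g$. As $\sum_PP\sigma_g(P)$ is a projection, it follows that
\begin{equation}\label{eq:pinch}
\norm{E_\cP(a)}_2^2=\sum_g\abs{a_g}^2r_\cP(g).
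\end{equation}

\begin{lemma}\label{lem:mixingrate}
If $\sigma$ has a free mixing factor, then $r(\sigma)=0$.
\end{lemma}
\begin{proof}
We may assume that $\sigma$ itself is mixing. If $\cP$ consists of $k$ sets of equal measure, then $r_\cP(g)\leq2/k$ for all $g$ outside a finite set. Refining $\cP$ does not increase $r_\cP$. Along a refining sequence of partitions which separates points, $r_\cP(g)$ tends to the measure of the fixed point set of $g$, which is zero for $g\ne0$. So some refinement satisfies the bound $2/k$ for all $g\neq0$.
\end{proof}

\begin{remark}
If $r(\sigma)\geq\rho>0$, then $\sigma$ is $\rho$-partially rigid, meaning that $\liminf_n\mu(E\cap g_nE)\geq\rho\mu(E)$ for some $g_n\to\infty$ and all measurable $E$. Indeed, take refining partitions $\cP_n$ which separate points, and $g_n\neq0$ with $r_{\cP_n}(g_n)\geq\rho-1/n$. Then $g_n\to\infty$ by freeness. A subsequential limit of the graph joinings of the $g_n$ gives mass at least $\rho$ to the diagonal. By ergodicity, its restriction to the diagonal is a multiple of $\mu$, and the claim follows.
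\end{remark}

\section{A gap estimate and precompactness}\label{sec:gap}

\textbf{Convention.} In this section we assume $r(\sigma)<\frac12$, and we fix a finite partition $\cP$ with $r\coloneqq\sup_{g\neq0}r_\cP(g)<\frac12$.

For $w\in\cU(A)$ and $\theta\in\Aut(M,A)$, put
\[
d(w)\coloneqq\min_{z\in\bT}\norm{w-z}_2=\sqrt{2-2\abs{\tau(w)}},\qquad
\eps(\theta)\coloneqq\sum_{P\in\cP}\norm{\theta(P)-P}_2.
\]
Note that $d(ww')\leq d(w)+d(w')$. Since $r<\frac12$, we can fix $d_0>0$ so small that
\[
c_0\coloneqq\big(1-\tfrac12d_0^2\big)\sqrt{1-r}-\sqrt r>0.
\]
The following lemma is the heart of the paper. Its constants do not depend on $h$. The element $k'$ in its proof is the usual intertwiner between two nearby partitions from perturbation theory, cf.\ \cite{christensen}.

\begin{lemma}\label{lem:gap}
Let $\theta\in\Aut(M,A)$ and $h\in\Gamma$, and put $w\coloneqq\theta(u_h)u_h^*\in\cU(A)$. If $d(w)\leq d_0$, then $d(w)\leq5\eps(\theta)/c_0$.
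\end{lemma}
\begin{proof}
Let $\cQ\coloneqq\sigma_h(\cP)$, and consider
\[
k\coloneqq wE_\cQ(w^*)=\sum_{Q\in\cQ}(wQw^*)Q,\qquad k'\coloneqq\sum_{Q\in\cQ}\theta(Q)Q.
\]
We estimate $\norm{k-E_\cP(k)}_2$ from above and from below.

If $Q=\sigma_h(P)$, then $wQw^*=\theta(u_h)P\theta(u_h)^*$, whereas $\theta(Q)=\theta(u_h)\theta(P)\theta(u_h)^*$. Hence $\norm{k-k'}_2\leq\eps(\theta)$. Now fix $P\in\cP$ and put $y\coloneqq P-\theta(P)$. Since $P$ commutes with every $Q\in\cQ$, and $\theta(P)$ commutes with every $\theta(Q)$, we have
\[
[P,k']=\sum_Q[y,\theta(Q)]Q=yk'-\sum_Q\theta(Q)yQ.
\]
Here $k'^*k'=\sum_QQ\theta(Q)Q\leq1$, and $x\mapsto\sum_Q\theta(Q)xQ$ is an orthogonal projection on $L^2(M)$. Thus $\norm{[P,k']}_2\leq2\norm{P-\theta(P)}_2$. As $k'-E_\cP(k')=\sum_P[k',P]P$, we get $\norm{k'-E_\cP(k')}_2\leq2\eps(\theta)$, and therefore
\begin{equation}\label{eq:upper}
\norm{k-E_\cP(k)}_2\leq3\eps(\theta).
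\end{equation}

Multiplying $w$ by a scalar of modulus one changes neither $k$ nor $d(w)$. For the lower bound we may therefore assume that $t\coloneqq\tau(w)\geq0$. Put $w_0\coloneqq w-t$. Since $w_0\in A$ has trace zero, \eqref{eq:pinch} gives
\[
\norm{E_\cQ(w_0^*)}_2\leq\sqrt r\norm{w_0}_2,\qquad
\norm{w-E_\cP(w)}_2=\norm{w_0-E_\cP(w_0)}_2\geq\sqrt{1-r}\norm{w_0}_2.
\]
From $k=tw+wE_\cQ(w_0^*)$ we thus obtain
\begin{equation}\label{eq:lower}
\norm{k-E_\cP(k)}_2\geq\big(t\sqrt{1-r}-\sqrt r\big)\norm{w_0}_2.
\end{equation}
We have $t=1-\frac12d(w)^2\geq1-\frac12d_0^2$ and $\norm{w_0}_2=\sqrt{1-t^2}\geq\sqrt{1-t}=d(w)/\sqrt2$. So \eqref{eq:upper} and \eqref{eq:lower} yield $c_0d(w)\leq3\sqrt2\,\eps(\theta)\le5\eps(\theta)$.
\end{proof}

\begin{proposition}\label{prop:uniform}
Let $\Gamma_0\subset\Gamma$ be a finitely generated subgroup. Then
\[
\sup_{g\in\Gamma_0}d(\theta(u_g)u_g^*)\to0\qquad\text{as }\theta\to\id\text{ in }\Aut(M,A).
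\]
\end{proposition}
\begin{proof}
Let $S$ be a finite symmetric generating set of $\Gamma_0$. Since $A$ is abelian, $g\mapsto w_g\coloneqq\theta(u_g)u_g^*$ is a homomorphism. For $\theta$ close enough to the identity, we have $5\eps(\theta)/c_0\leq d_0/2$ and $d(w_s)\leq d_0/2$ for all $s\in S$. We claim that then $d(w_g)\leq5\eps(\theta)/c_0$ for every $g\in\Gamma_0$. This is clear for $g=0$. If it holds for $g$ and if $s\in S$, then $d(w_{g+s})\leq d(w_g)+d(w_s)\leq d_0$, so it holds for $g+s$ by Lemma~\ref{lem:gap}. The claim follows by induction on the word length, and it implies the proposition.
\end{proof}

We now bring in the second decomposition.

\begin{corollary}\label{cor:precompact}
Let $\Gamma_0\subset\Gamma$ be a finitely generated subgroup. There is a map $\ell:\Gamma_0\to\Lambda$ such that $\{v_{\ell(g)}^*u_g\mid g\in\Gamma_0\}$ has compact closure in $\cU(A)$.
\end{corollary}
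\begin{proof}
The dual action $\theta_\chi(cv_\lambda)\coloneqq\chi(\lambda)cv_\lambda$ is a continuous homomorphism from $\widehat\Lambda$ to $\Aut(M,A)$. Define probability measures on $\Lambda$ by $m_g(\lambda)\coloneqq\abs{\tau(v_\lambda^*u_g)}^2$. Then
\[
\tau(\theta_\chi(u_g)u_g^*)=\sum_\lambda m_g(\lambda)\chi(\lambda)\eqqcolon\widehat m_g(\chi).
\]
Let $0<\eta<\frac14$. By Proposition~\ref{prop:uniform}, there is a neighborhood of the identity in $\widehat\Lambda$ on which $\abs{\widehat m_g}^2\geq1-\eta$ for all $g\in\Gamma_0$. Let $f\in L^1(\widehat\Lambda)$ be a probability density supported in this neighborhood, and put $\widehat f(\lambda)\coloneqq\int\chi(\lambda)f(\chi)\,d\chi$. By the Riemann--Lebesgue lemma, $|\widehat f|\leq\frac12$ outside a finite set $F_\eta\subset\Lambda$. Hence
\[
1-\eta\leq\sum_{\lambda,\lambda'}m_g(\lambda)m_g(\lambda')\widehat f(\lambda-\lambda')\leq1-\frac12\sum_{\lambda-\lambda'\notin F_\eta}m_g(\lambda)m_g(\lambda').
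\]
So for every $g\in\Gamma_0$, some translate of $F_\eta$ has $m_g$-measure at least $1-2\eta$.

Choose $\ell(g)$ with $m_g(\ell(g)+F_{1/8})\geq\frac34$. For any $\eta<\frac14$, the translate of $F_\eta$ found above has measure greater than $\frac12$, so it meets $\ell(g)+F_{1/8}$. Therefore $m_g(\ell(g)+K_\eta)\geq1-2\eta$, where $K_\eta\coloneqq F_{1/8}-F_\eta+F_\eta$ is finite and independent of $g$. In other words, every $v_{\ell(g)}^*u_g$ is within $\sqrt{2\eta}$ of the span of $\{v_\lambda\mid\lambda\in K_\eta\}$. These unitaries thus form a totally bounded subset of the complete metric space $\cU(A)$.
\end{proof}

\section{Joinings and conjugacy}\label{sec:joinings}

In this section, the actions are only assumed to be free and ergodic. We record the position of $C$ with respect to the first decomposition by the two algebras
\[
D\coloneqq\{S_b(c)\mid b\in B,\ c\in C\}''\subset\bB(\cH),\qquad
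\cA\coloneqq(B\ot1)\vee\pi(C)\subset B\otb D.
\]
The algebra $\cA$ is always abelian, since $B\ot1$ is central in $B\otb\bB(\cH)$. It is preserved by $\id\ot\Ad v_\lambda$, because $v_\lambda$ normalizes $C$. It is also preserved by $\sigma_g\ot\Ad u_g^*$, which fixes $\pi(M)$ pointwise by \eqref{eq:covariance}. Thus
\begin{equation}\label{eq:invariance}
\big(\sigma_g\ot\Ad(u_g^*v_\lambda)\big)(\cA)=\cA\qquad(g\in\Gamma,\ \lambda\in\Lambda).
\end{equation}

\begin{proposition}\label{prop:criterion}
The following are equivalent.
\begin{enumerate}
\item $\bT\Gamma=\bT\Lambda$.
\item $D$ is abelian, that is, the two copies of $C$ in the relatively independent self-joining $(B\otb B)\cross\Gamma$ commute.
\end{enumerate}
If these conditions hold, then $\sigma$ and $\beta$ are conjugate. If in addition $r(\sigma)<1$, then $C=wBw^*$ for some $w\in\cU(A)$.
\end{proposition}
\begin{proof}
$(1)\Rightarrow(2)$. By (1) and \eqref{eq:invariance}, $\cA$ is preserved by every $\sigma_g\ot\id$. By the mean ergodic theorem, the averages of the $\sigma_g$ over a F\o lner sequence converge weakly to $\tau(\cdot)1$. Applying \eqref{eq:weak} to $(b\ot1)\pi(c)$, we get $1\ot S_b(c)\in\cA$. Hence $D$ is abelian.

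$(2)\Rightarrow(1)$. By \eqref{eq:covariance}, both $\pi(C)$ and $\pi(u_gCu_g^*)$ lie in the abelian algebra $B\otb D$. So $u_g\in\bT\Lambda$ by Lemma~\ref{lem:normalizer}.

\emph{Conjugacy of the actions.} Assume (1) and (2). Since $M=C\cross\Lambda$, the map $c\ot a\mapsto ca$ extends to a unitary
\[
W:L^2(C)\ot\cH\to L^2(M)=L^2(B)\ot\cH,\qquad W(c\ot\xi)=\pi(c)(1\ot\xi).
\]
We have $\langle b^*\ot\eta,W(c\ot\xi)\rangle=\langle\eta,S_b(c)\xi\rangle$, so the matrix entries of $W$ belong to $D$. Write $D\cong L^\infty(\Omega,\nu)$ for a standard probability space $(\Omega,\nu)$. Then $W$ corresponds to a measurable family of unitaries $W_\omega:L^2(C)\to L^2(B)$, and for $c\in C$ the element $\pi(c)\in B\otb D$ corresponds to the bounded $B$-valued function $\omega\mapsto W_\omega(c)$.

Let $C_0\subset C$ be a countable unital $^*$-subring which is weakly dense and invariant under all $\Ad u_g$. Since $\pi$ is a homomorphism satisfying \eqref{eq:covariance}, almost every $\omega$ has the property that $W_\omega(C_0)\subset B$, $W_\omega(1)=1$, and
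\[
W_\omega(cc')=W_\omega(c)W_\omega(c'),\qquad W_\omega(u_gcu_g^*)=\sigma_g(W_\omega(c))
\]
for all $c,c'\in C_0$ and $g\in\Gamma$. Fix such an $\omega$. For $c\in C_0$, the operator $W_\omega cW_\omega^*$ is multiplication by $W_\omega(c)$. So $\Ad W_\omega$ maps $C$ into $B$, and it is onto because $C$ is maximal abelian in $\bB(L^2(C))$. This isomorphism preserves the traces, and it intertwines $\beta_{\delta(g)}=\Ad u_g|_C$ with $\sigma_g$, where $\delta$ is as in \eqref{eq:delta}.

\emph{Conjugacy of the Cartan subalgebras.} Assume moreover that $r\coloneqq\sup_{g\ne0}r_\cP(g)<1$ for some partition $\cP$. Let $\cV$ be the Polish space of unitaries $L^2(C)\to L^2(B)$, on which $\Gamma$ acts by $V\mapsto\sigma_gV$. For a Borel set $O\subset\cV$, let $e(O)\in D$ be the indicator function of $\{\omega\mid W_\omega\in O\}$. By \eqref{eq:covariance}, $\Ad u_g$ preserves $D$, and it sends $S_b(c)$, which is the function $\omega\mapsto\langle b^*,W_\omega(c)\rangle$, to the function $\omega\mapsto\langle b^*,\sigma_gW_\omega(c)\rangle$. Matrix coefficients generate the Borel structure of $\cV$, so
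\begin{equation}\label{eq:imprimitivity}
u_ge(O)u_g^*=e(\sigma_g^{-1}O).
\end{equation}
For $g\neq0$ we have $\sum_P\norm{\sigma_g(P)-P}_2^2\geq2(1-r)$. By the triangle inequality, each of the open sets
\[
O_{V_0}\coloneqq\Big\{V\in\cV\ \Big|\ \sum_{P\in\cP}\norm{VV_0^*(P)-P}_2^2<\tfrac12(1-r)\Big\}\qquad(V_0\in\cV)
\]
therefore has pairwise disjoint $\Gamma$-translates. Countably many of them cover $\cV$, so $e\coloneqq e(O_{V_0})\neq0$ for some $V_0$. By \eqref{eq:imprimitivity}, the projections $u_geu_g^*$ are pairwise orthogonal.

Since $M=C\vee A$, the algebra $D\vee A$ contains the slices of all elements of $M$, and so it equals $\bB(\cH)$. If $f\leq e$ is a non-zero projection in $D'$, then $\sum_gu_gfu_g^*$ commutes with $D$ and with $A$. This sum is thus equal to $1$, which forces $f=e$. Hence $e$ is a minimal projection of $D'$. As $D\subset D'$, we get $De=\C e$. Then $\bB(e\cH)=eD'e=\C e$, so $e$ has rank one.

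Let $w\in L^2(A)$ be a unit vector in the range of $e$. Then $\tau(u_g\abs{w}^2)=0$ for $g\ne0$, which means that $w\in\cU(A)$. We have $u_geu_g^*=we_gw^*$. So the abelian algebra $D$ contains the masa $w\ell^\infty(\Gamma)w^*$ of $\bB(\cH)$, and is equal to it. It follows that $\pi(w^*Cw)\subset B\otb\ell^\infty(\Gamma)$. By \eqref{eq:inB} we get $w^*Cw\subset B$, with equality because $C$ is a masa.
\end{proof}

The next lemma is where precompactness meets weak mixing. We will use it with $Z=\C1$, and with $Z$ the Kronecker factor.

\begin{lemma}\label{lem:limit}
Let $Z\subset B$ be a von Neumann subalgebra. Suppose that $g_n\in\Gamma$ and $\lambda_n\in\Lambda$ are such that $\sigma_{g_n}\to E_Z$ weakly and $v_{\lambda_n}^*u_{g_n}\to w$ in $\cU(A)$. Then $w\in\bT\Lambda$ and $(E_Z\ot\id)(\cA)\subset\cA$.
\end{lemma}
\begin{proof}
Put $w_n\coloneqq v_{\lambda_n}^*u_{g_n}$ and let $a\in\cA$. By \eqref{eq:invariance}, $(1\ot w_n^*)(\sigma_{g_n}\ot\id)(a)(1\ot w_n)\in\cA$. The middle factor is bounded and converges weakly by \eqref{eq:weak}, and $w_n\to w$ strongly. Passing to the limit, we obtain
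\begin{equation}\label{eq:limit}
(E_Z\ot\id)(\cA)\subset\cA_w\coloneqq(\id\ot\Ad w)(\cA).
\end{equation}

We claim that $\cA\subset\cA_w$. Let $\cQ$ be a finite partition of $X$, and put $Z_\cQ\coloneqq Z\vee\cQ$. For $Q\in\cQ$ and $b\in B$, we can write $QE_{Z_\cQ}(b)=Qz$ with $z\in Z$. Then $E_Z(Qb)=E_Z(Q)z$, so $QE_Z(Q)E_{Z_\cQ}(b)=QE_Z(Qb)$. For $a\in\cA$, this identity gives
\[
(QE_Z(Q)\ot1)\,(E_{Z_\cQ}\ot\id)(a)=(Q\ot1)\,(E_Z\ot\id)\big((Q\ot1)a\big).
\]
The right-hand side lies in $\cA_w$ by \eqref{eq:limit}, because both $\cA$ and $\cA_w$ contain $B\ot1$. The support projection of $QE_Z(Q)$ is $Q$. Multiplying by bounded truncations of its inverse and passing to the limit, we get $(Q\ot1)(E_{Z_\cQ}\ot\id)(a)\in\cA_w$. Summing over $Q$ gives $(E_{Z_\cQ}\ot\id)(a)\in\cA_w$. Along a refining sequence of partitions which generates $B$, we have $E_{Z_\cQ}\to\id$ weakly. So $a\in\cA_w$, as claimed.

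The abelian algebra $\cA_w$ therefore contains both $\pi(C)$ and $\pi(wCw^*)$. By Lemma~\ref{lem:normalizer}, $w\in\bT\Lambda$. Hence $\cA_w=\cA$, and \eqref{eq:limit} gives the second assertion.
\end{proof}

\section{Proofs of the rigidity theorems}\label{sec:proofs}

\subsection{Weakly mixing actions}

\begin{proof}[Proof of Theorem~\ref{thm:rate}(i)]
Let $\Gamma_0$ be a finitely generated subgroup whose action is weakly mixing, and choose $g_n\in\Gamma_0$ with $\sigma_{g_n}\to\tau(\cdot)1$ weakly. By Corollary~\ref{cor:precompact}, we may pass to a subsequence along which $v_{\ell(g_n)}^*u_{g_n}$ converges in $\cU(A)$. Lemma~\ref{lem:limit}, applied with $Z=\C1$, shows that $1\ot S_b(c)\in\cA$ for all $b\in B$ and $c\in C$. So $D$ is abelian. By Proposition~\ref{prop:criterion}, we have $\bT\Gamma=\bT\Lambda$ and $C=wBw^*$ with $w\in\cU(A)$. Hence $\Theta$ is standard.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
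By Lemma~\ref{lem:mixingrate}, $r(\sigma)=0$. The group $\Gamma$ has an infinite cyclic subgroup, and the restriction of $\sigma$ to it is mixing. So Theorem~\ref{thm:rate}(i) applies.
\end{proof}

Let $N(\sigma)$ be the normalizer of $\sigma(\Gamma)$ in $\Aut(B,\tau)$. It acts on $\Gamma$, and hence on $\widehat\Gamma$.

\begin{corollary}\label{cor:aut}
If $\sigma$ is as in Theorem~\ref{thm:mixing} or Theorem~\ref{thm:rate}(i), then
\[
\Aut(M,A)/\Ad\cU(A)\cong\widehat\Gamma\rtimes\big(N(\sigma)/\sigma(\Gamma)\big).
\]
\end{corollary}
\begin{proof}
Characters of $\Gamma$ and elements of $N(\sigma)$ induce automorphisms of the pair. This gives a homomorphism $\widehat\Gamma\rtimes N(\sigma)\to\Aut(M,A)/\Ad\cU(A)$, which is onto because every automorphism of the pair is standard. Suppose that $(\chi,\Delta)$ induces $\Ad w$ with $w\in\cU(A)$. Then $w$ normalizes $B$, so $w\in\bT u_g$ for some $g$, by Lemma~\ref{lem:normalizer} applied to the first decomposition. Thus $\chi=1$ and $\Delta=\sigma_g$. Conversely, $(1,\sigma_g)$ induces $\Ad u_g$.
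\end{proof}

\subsection{Transformations with eigenvalues}

If $\sigma$ has eigenvalues, then $A$ has non-trivial normalizers in the compact extension $Z_\sigma\cross\Gamma$, and these need not normalize $\bT\Gamma$. For $\Z$-actions, we show that they account for the whole discrepancy between the two groups.

\begin{proof}[Proof of Theorem~\ref{thm:rate}(ii)]
Write $u\coloneqq u_1$ and $v\coloneqq v_1$.

\emph{Step 1. After possibly replacing $v$ by $v^*$, the unitary $\zeta\coloneqq uv^*$ takes countably many values.} By Corollary~\ref{cor:precompact}, $u^n=v^{\ell(n)}w_n$, where the $w_n$ lie in a compact subset of $\cU(A)$. The unitaries $v^{\ell(m+n)-\ell(m)-\ell(n)}=w_mw_nw_{m+n}^*$ then also lie in a compact set. Since the powers of $v$ are orthonormal, $\ell(m+n)-\ell(m)-\ell(n)$ is bounded. Consequently $\kappa\coloneqq\lim_{n\to\infty}\ell(n)/n$ exists, and $\ell(n)-\kappa n$ is bounded on $\Z$.

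Identify $A$ with $L^\infty([0,1))$ in such a way that $v(t)=e^{2\pi it}$, and put $\zeta(t)\coloneqq u(t)e^{-2\pi i\kappa t}$. The powers $\zeta^n(t)=w_n(t)e^{2\pi i(\ell(n)-\kappa n)t}$ form a precompact subset of $\cH$. Thus $1\in\cH$ lies in the closed span of the eigenvectors of $\zeta$. This means that $\zeta=\sum_j\zeta_jp_j$ for countably many scalars $\zeta_j\in\bT$ and non-zero projections $p_j\in A$ with sum $1$.

Since $u$ is a Haar unitary generating $A$, the map $u:[0,1)\to\bT$ is measure-preserving, and it is injective on a conull Borel set. In particular, $\kappa\neq0$. Inside this conull set, choose a Borel set $E$ of positive measure and of diameter less than $1/\abs\kappa$ on which $\zeta$ is constant. The measure of $u(E)$ equals both $\abs E$ and $\abs\kappa\abs E$. So $\kappa=\pm1$. Replacing $v$ by $v^*$ and $\beta_1$ by its inverse if necessary, we have $u=\zeta v$.

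\emph{Step 2. All $\zeta_j$ lie in one coset of the group $\Sigma\subset\bT$ of eigenvalues of $\sigma_1$.} Let $\Sigma'$ be the countable group generated by $\Sigma$ and the $\zeta_j$, and let $\chi$ be a character of the discrete group $\Sigma'$ which is trivial on $\Sigma$. Fix $\eta>0$. Given finitely many $s\in\Sigma'$, Kronecker's theorem shows that the $n$ with $\abs{s^n-\chi(s)}<\eta$ for all these $s$ form a non-empty Bohr set, which has positive lower density. Given finitely many $b,b'\in B\ominus Z_\sigma$, the Koopman--von Neumann theorem shows that the $n$ with $\abs{\tau(b'\sigma_n(b))}<\eta$ for all these $b,b'$ form a set of density one. These two sets intersect. A diagonal argument thus gives a sequence $n_k$ such that $s^{n_k}\to\chi(s)$ for all $s\in\Sigma'$ and $\sigma_{n_k}\to E_{Z_\sigma}$ weakly. Along this sequence,
\[
v^{-n_k}u^{n_k}=\zeta^{n_k}\to z\coloneqq\sum_j\chi(\zeta_j)p_j.
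\]
By Lemma~\ref{lem:limit}, $z$ is a scalar multiple of a power of $v$. As $z$ takes countably many values, it is a scalar. Thus $\chi(\zeta_j/\zeta_1)=1$ for all $j$ and all such $\chi$, which gives $\zeta_j/\zeta_1\in\Sigma$.

\emph{Step 3. Conclusion.} Replacing $v$ by $\zeta_1v$ does not change $\beta$, so we may assume that all $\zeta_j$ belong to $\Sigma$. By ergodicity, there are unitaries $b_j\in Z_\sigma$ with $ub_ju^*=\overline{\zeta_j}\,b_j$. Then
\begin{equation}\label{eq:intertwine}
u\,b_jp_j=\overline{\zeta_j}\,b_jup_j=b_jp_j\,v.
\end{equation}
Write $p_j=1_{E_j}(v)$ with disjoint Borel sets $E_j\subset\bT$. By \eqref{eq:intertwine}, $1_{E_j}(u)b_jp_j=b_jp_j1_{E_j}(v)=b_jp_j$. So the partial isometries $b_jp_j$ have orthogonal ranges. Their sum $y$ is an isometry in $M$, hence a unitary, and $yvy^*=u$.

Now $M=(yCy^*)\cross\Z$ is a decomposition with canonical unitary $u$, and its transformation is isomorphic to $\beta_1$. Proposition~\ref{prop:criterion} applies to it with $\delta=\id$, and shows that $\sigma_1$ is isomorphic to $\beta_1$.
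\end{proof}

\begin{example}\label{ex:anzai}
Let $T(x,y)=(x+\alpha,y+x)$ on $(\mathbb R/\Z)^2$, with $\alpha$ irrational. For $n\neq0$, the second coordinates of $(x,y)$ and $T^n(x,y)$ are independent. If $\cP$ divides the second coordinate into $k$ equal arcs, then $r_\cP(n)=1/k$ for all $n\ne0$. So $r(T)=0$, and Theorem~\ref{thm:rate}(ii) applies to $T$ and to all its ergodic extensions.
\end{example}

\section{The generic transformation}\label{sec:generic}

By Proposition~\ref{prop:criterion}, it suffices to recover the group from the pair. In the setting of Theorem~\ref{thm:generic}, this can be done using only the $A$-bimodule $L^2(M)\ominus L^2(A)$. The description of this bimodule in terms of the spectrum of the action, which we recall in the proof, is due to Neshveyev and St\o rmer \cite{NS}.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
We write the dual groups additively, and we identify them as Borel probability spaces by means of $L^\infty(\widehat\Gamma)=A=L^\infty(\widehat\Lambda)$. This gives one probability space $\Omega$ with two group laws, $+$ and $+'$. Let $m$ and $m'$ be probability measures representing the maximal spectral types of $\sigma$ and $\beta$ on the functions of mean zero. By Lemma~\ref{lem:wm}, both are atomless.

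Let $b\in B$ have trace zero and spectral measure $m_b$. For $g,h\in\Gamma$ we have
\[
\langle b,u_gbu_h\rangle=\tau(b^*\sigma_g(b))\,\tau(u_{g+h})=\iint u_g(\omega+s)u_h(\omega)\,dm_b(s)\,d\omega.
\]
Such vectors $b$ generate the bimodule $L^2(M)\ominus L^2(A)$. Hence the joint spectral type of the right and left actions of $A$ on this bimodule is the law of $(\omega,\omega+s)$, where $\omega$ is uniform and $s$ is independent of it with law $m$. The second decomposition gives the same measure class. So for almost every $\omega$, the translates $\omega+m$ and $\omega+'m'$ are equivalent measures. Both random walks preserve the measure of $\Omega$. It follows that the laws on $\Omega^3$ of the two-step paths
\[
(\omega,\ \omega+s,\ \omega+s+t)\qquad\text{and}\qquad(\omega,\ \omega+'s',\ \omega+'s'+'t')
\]
are equivalent, where $(s,t)$ has law $m\times m$ and $(s',t')$ has law $m'\times m'$.

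Let $F$ and $F'$ be the involutions of $\Omega^3$ which interchange the two increments of a path, for $+$ and $+'$ respectively. Each preserves the corresponding law, so both preserve the common measure class. Both fix the endpoints of every path. Their fixed point sets are null, because $m$ and $m'$ are atomless.

The Koopman representation on $L^2(X\times X)$ contains $L^2(m\times m)$, on which $g$ acts as multiplication by $u_g(s+t)$. Since the multiplicity is at most two, the map $(s,t)\mapsto s+t$ is at most two-to-one on a conull set. We may take this set to be symmetric and disjoint from the diagonal. Thus, on a conull set of paths, the endpoints determine the path up to $F$. We conclude that $F'=F$ almost everywhere.

Fix $\lambda\in\Lambda$. Since $v\coloneqq v_\lambda$ is a character for $+'$, the equality $F=F'$ gives
\[
v(\omega+s+t)\,v(\omega)=v(\omega+s)\,v(\omega+t)
\]
for almost all $(\omega,s,t)$. So for $m$-almost every $s$, the function $v(\cdot+s)\overline v$ is invariant under translation by $m$-almost every $t$. By freeness, $g=0$ is the only element of $\Gamma$ with $u_g=1$ $m$-almost everywhere. Looking at Fourier coefficients, we see that $v(\cdot+s)\overline v$ is a constant $c(s)$. Every $g$ with $\tau(u_g^*v)\neq0$ then satisfies $u_g(s)=c(s)$ for $m$-almost every $s$. Again by freeness there is only one such $g$, and so $v\in\bT\Gamma$. Hence $\bT\Lambda=\bT\Gamma$, and the actions are conjugate by Proposition~\ref{prop:criterion}.

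Finally, Ageev \cite{ageev} and Ryzhikov \cite{ryzhikov} proved that for $T$ in a comeager set of weakly mixing transformations, $T\times T$ has homogeneous spectrum of multiplicity two on the functions of mean zero. This gives the last assertion.
\end{proof}

\begin{remark}\label{rem:limits}
Our method has two limitations. First, Proposition~\ref{prop:uniform} gives no information about a finite subgroup, so we make no claim about general mixing actions of torsion groups. Second, the lower bound \eqref{eq:lower} is void when $r\geq\frac12$. Among weakly mixing transformations, we therefore do not treat those which are $\frac12$-partially rigid and whose Cartesian square has spectral multiplicity greater than two. The threshold $\frac12$ enters only through Proposition~\ref{prop:uniform}, and we do not know whether that proposition holds whenever $r(\sigma)<1$.
\end{remark}

\end{document}
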